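# Spanning Tree Backbones: Fitting Trees to Dissimilarities within a Constant Factor in Every $\ell_p$ Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** In cluster analysis and phylogenetics, a basic task is to approximate the dissimilarities among $n$ objects by an ultrametric or a tree metric. Constant-factor algorithms are known for the $\ell_1$ and $\ell_\infty$ errors. For least squares, and for every other $1<p<\infty$, the best previous factor we know of is $O\{(\log n\log\log n)^{1/p}\}$, due to Ailon and Charikar, who asked whether a constant is possible. We give a deterministic polynomial-time algorithm whose factor is bounded by one absolute constant for all $1\le p<\infty$, for both ultrametrics and tree metrics. It also gives a constant factor for every nondecreasing loss that satisfies a doubling condition. We first widen the data into intervals that obey the path optimality of a minimum spanning tree along short paths. We then combine $O(\log n)$ minimum spanning trees by a vote. The analysis shows that each large error is explained either by wide intervals or by many more errors of comparable size.

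## 1 Introduction

Data on a set $V$ of $n$ objects often come as a symmetric matrix $D$ of nonnegative dissimilarities with zero diagonal, and one wishes to summarize them by a tree. There are two standard summaries. An *ultrametric* is such a matrix $U$ with $U_{uv}\le\max(U_{uw},U_{wv})$ for all $u,v,w$; it records the merging heights of a hierarchical clustering. A *tree metric* records the path lengths in a tree with nonnegative edge lengths whose nodes include $V$. In either class, the fitting problem is
$$
\min_M \|D-M\|_p,\qquad \|D-M\|_p^p=\sum_{\{u,v\}}|D_{uv}-M_{uv}|^p. \tag{1}
$$
The least squares case $p=2$ goes back to Hartigan (1967) and Cavalli-Sforza and Edwards (1967).

Exact fitting is NP-hard in general (Křivánek and Morávek, 1986; Day, 1987), so much of the literature concerns approximation. The main results are as follows. (i) For $p=\infty$, Farach et al. (1995) found the best ultrametric exactly, and Agarwala et al. (1999) obtained a factor of 3 for tree metrics. (ii) For finite $p$, Harb et al. (2005) gave bounds depending on the number of distinct entries. Ailon and Charikar (2011) obtained $O\{(\log n\log\log n)^{1/p}\}$ and asked whether a constant can be achieved. (iii) For $p=1$, Cohen-Addad et al. (2024) achieved a constant, which An et al. (2025) improved. (iv) For the number of altered entries, constants were obtained by Cohen-Addad et al. (2022), Charikar and Gao (2024) and Kipouridis (2023). To our knowledge, the bound in (ii) has not been improved for any fixed $1<p<\infty$.

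The difficulty is visible when the hierarchy is cut at a height $t$. A pair placed on the wrong side of this cut contributes $p|D_{uv}-t|^{p-1}\,dt$ to the cost. At $p=1$, all pairs weigh the same. For $p>1$, each height poses a weighted correlation clustering problem. With general weights, that problem is equivalent to multicut, for which only logarithmic factors are known (Demaine et al., 2006).

Our approach is related to the backbone idea of Duan and Dunson (2021). They summarize a noisy dissimilarity matrix by its minimum spanning tree, and use the path optimality of this tree to reduce recovery to order comparisons along paths. Their guarantee rests on all entries being accurate at once. In (1), a few entries may be arbitrarily wrong. Can comparisons along paths still control the fit?

We show that they can, and that short paths suffice. For every $1\le p<\infty$, our algorithm solves (1) within a factor of
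$$
2^{10+21/p}\ \text{ for ultrametrics},\qquad 2^{13+23/p}\ \text{ for tree metrics}.
$$
This answers the question of Ailon and Charikar, with a constant that depends on neither $n$ nor $p$. The same proof covers the Huber loss, truncated losses, and the count of altered entries.

Several ingredients have been used before. The link between spanning trees and hierarchies is due to Gower and Ross (1969). Our widening step is a greedy covering algorithm in the manner of Bar-Yehuda and Even (1981) and Koufogiannakis and Young (2013). Our spanning trees are versions of robust single linkage (Chaudhuri and Dasgupta, 2010; Campello et al., 2013). Majority-based merging appears in Balcan et al. (2014), and Cohen-Addad et al. (2024) and An et al. (2025) build hierarchies bottom-up from concentrated clusters. The last step of our analysis is the good-$\lambda$ device of Burkholder and Gundy (1970). The new part is the rounding of short-path constraints, with the two counting inequalities of Theorem 2.

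## 2 Spanning Tree Formulation

We first recall how a spanning tree solves the problem when every entry has a known tolerance, and then relax that requirement. Throughout, a *pair* is an unordered pair of distinct nodes. Sums and counts run over pairs unless stated otherwise; for example, $\#\{U-b>s\}$ is the number of pairs $e$ with $U_e-b_e>s$.

### 2.1 Reading a Hierarchy from the Spanning Tree

Give the complete graph on $V$ nonnegative weights $b$, and take a minimum spanning tree. Let $\bar b_{uv}$ be the largest weight on the tree path from $u$ to $v$. Path optimality says that $\bar b\le b$. Moreover, $\bar b$ is the largest ultrametric below $b$. Hence an ultrametric with $a\le U\le b$ exists if and only if
$$
a_{uv}\le\max_{e\in\pi}b_e \tag{2}
$$
for every pair $uv$ and every path $\pi$ from $u$ to $v$. This is the sandwich problem of Farach et al. (1995).

The tree alone is fragile, since one low entry can join two large clusters. On the other hand, choosing the cheapest intervals that satisfy (2) is as hard as the original problem.

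### 2.2 Path Optimality on Short Paths

Fix an integer $\Lambda\ge3$, and set
$$
R=7\Lambda^2,\qquad K=3R+2.
$$
We call arrays $a\le b$, with $b\ge0$, *$K$-consistent* if (2) holds for all paths with at most $K$ edges.

Let $G_t$ be the graph with edge set $\{e:b_e\le t\}$; we refer to $t$ as time. Write $d_t$ for its hop distance, and $B_t(S,r)$ for the set of nodes within distance $r$ of a node or set $S$. Put $N_t(u)=B_t(u,1)$. Consistency enters only through the implication
$$
u\neq v,\quad d_t(u,v)\le K\quad\Longrightarrow\quad a_{uv}\le t. \tag{3}
$$

**Remark 1.** Consistency gives no entrywise guarantee. On $V=\{1,\ldots,n\}$, the arrays $b_{uv}=\log|u-v|$ and $a=b-\log K$ are $K$-consistent. Yet every ultrametric differs from $b$ by at least $\frac12\log(n-1)$ in some entry. We will therefore control how many errors are large.

### 2.3 Loss Specification

We allow any nondecreasing loss $\phi:[0,\infty)\to[0,\infty)$ such that, for a given $\Delta\ge1$,
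$$
\phi(0)=0,\qquad \phi(2x)\le\Delta\,\phi(x)\quad\text{for all }x\ge0. \tag{4}
$$
The cost of a fit $M$ is $\mathcal L(M)=\sum_e\phi(|D_e-M_e|)$. The loss $x^p$ has $\Delta=2^p$. The Huber loss and $\min(x^2,1)$ have $\Delta=4$, and $1(x>0)$ has $\Delta=1$.

## 3 Properties

### 3.1 One Backbone for Each Cluster Size

For an integer $j\ge0$, call a node $u$ *$j$-heavy* at time $t$ if $|B_t(u,3)|\ge\Lambda^j$. A *$j$-component* is a connected component of the subgraph of $G_t$ induced by the $j$-heavy nodes.

For each $j\le\log_\Lambda n$, a single spanning tree holds the $j$-components at all times. Let $\sigma_j(u)$ be the first time $t\ge0$ at which $u$ is $j$-heavy, and take a minimum spanning tree for the weights $\max\{b_{uv},\sigma_j(u),\sigma_j(v)\}$. Delete its edges of weight above $t$ and the nodes that are not yet $j$-heavy. By path optimality, the remaining pieces are the $j$-components at time $t$.

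### 3.2 Compact Components and Proposals

We call a $j$-component $Z$ *compact* if $|B_t(Z,3)|<\Lambda^{j+2}$. The next lemma shows that a component is either short or surrounded by many nodes. The proofs of all statements are in the supplementary materials.

**Lemma 1.** *Let $Z$ be a $j$-component at time $t$, and let $x\in Z$. If $Z$ is compact, then $Z\subseteq B_t(x,R)$. Otherwise, $|B_t(x,R+3)|\ge\Lambda^{j+2}$.*

At a fixed time, each $(j+1)$-component lies inside a $j$-component. So any two components, of any levels, are nested or disjoint. The *proposals* at time $t$ are the inclusion-maximal sets among the compact components of all levels. They are pairwise disjoint, and each has $d_t$-diameter at most $R$.

Proposals at different times need not be nested, because a growing component can cease to be compact. The algorithm below reconciles them.

## 4 Computation

The algorithm has two stages: (i) widening the entries of $D$ into consistent intervals; (ii) merging groups of nodes according to the proposals.

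### 4.1 Widening the Entries

Each pair carries a radius $r_e$ and a credit $c_e$. When a short path violates (2), all the pairs involved gain equal credit, until one of them can pay for a radius that removes the violation.

> **Algorithm 1: Widening**
>
> Set $r=c=0$. While $a=D-r$ and $b=D+r$ are not $K$-consistent:
> 1. Find a pair $e_0$ and a simple path $e_1,\ldots,e_m$ joining its ends, with $m\le K$ and $a_{e_0}>\max_{i\ge1}b_{e_i}$.
> 2. Put $\theta_i=D_{e_0}-D_{e_i}$ for $i\ge1$, and $\theta_0=\min_{i\ge1}\theta_i$.
> 3. Choose $i^*\in\{0,\ldots,m\}$ minimizing $\phi(\theta_i)-c_{e_i}$, and let $\delta$ be the positive part of this minimum.
> 4. Add $\delta$ to each of $c_{e_0},\ldots,c_{e_m}$, and set $r_{e_{i^*}}=\theta_{i^*}$.

**Theorem 1 (Cost of consistency).** *Algorithm 1 stops after $O(n^4)$ iterations with $K$-consistent arrays $a\le D\le b$. For every ultrametric $U^*$,*
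$$
\sum_e\phi(b_e-a_e)\le\Delta^2(K+1)\,\mathcal L(U^*).
$$

### 4.2 The Propose-and-Merge Step

We say that a set $P$ *votes for* a proposal $Z$ if $|P\setminus Z|\le|P|/\Lambda$. Since $\Lambda\ge3$, a nonempty set votes for at most one proposal at a time.

> **Algorithm 2: Propose and merge**
>
> Start with each node in its own group. For each distinct value $t$ of $b$, in increasing order:
> 1. Find the proposals at time $t$.
> 2. For each proposal, merge all the current groups that vote for it.
>
> Return $U$, where $U_{uv}$ is the time at which $u$ and $v$ first share a group.

At time $\max_e b_e$, the graph is complete and $V$ is a proposal. Hence $U$ is finite, and it is an ultrametric because the partitions only coarsen.

Write $P_t(u)$ for the group of $u$ after all merges at times at most $t$. A merged group votes for the proposal that formed it. Therefore, at every time $t\ge\min_e b_e$,
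$$
P_t(u)\text{ and }P_t(v)\text{ vote for the same proposal at time }t\quad\Longrightarrow\quad U_{uv}\le t. \tag{5}
$$

**Remark 2.** A violated path can be found by one breadth-first search for each pair. Even this crude implementation uses $O(n^8)$ arithmetic operations, comparisons and evaluations of $\phi$ for the two stages together, regardless of $K$. For rational data and $\phi(x)=x^p$ with integer $p$, the bit lengths are polynomial in the input size and $p$.

## 5 Theoretic Study

### 5.1 Concentration of the Groups

From now on, a *group* is any set that occurs as a group during Algorithm 2. Any two groups are nested or disjoint. The *core* of a singleton is itself. The core of a group $P$ formed by merging two or more groups through a proposal $Z$ is $P\cap Z$.

A core misses at most $|P|/\Lambda$ nodes of its group, and it has diameter at most $R$ from the time the group is formed. A whole group may have a much larger diameter, but its remote part is thin. To state this, fix a time $t$ and a node $y$, and split $V$ into
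$$
\begin{aligned}
\mathrm{Near}&=\{v:d_t(y,v)\le R+1\},\\
\mathrm{Mid}&=\{v:R+2\le d_t(y,v)\le K\},\\
\mathrm{Far}&=\{v:d_t(y,v)>K\}.
\end{aligned}
$$

**Lemma 2.** *Let $P$ be a group formed no later than $t$, and put $\eta=1/(\Lambda-1)$.*

*(a) If the core of $P$ meets $\mathrm{Near}$, then $|P\cap\mathrm{Far}|\le\eta\,|P\cap\mathrm{Mid}|$.*

*(b) If the core of $P$ meets $\mathrm{Far}$, then $|P\cap\mathrm{Near}|\le\eta\,|P\cap\mathrm{Mid}|$.*

This lets us count the pairs that merge too early and those that merge too late.

**Theorem 2 (Early and late merges).** *Let $a\le b$ be $K$-consistent, and let $U$ be the output of Algorithm 2. For every $\lambda>0$,*
$$
\#\{a-U>\lambda\}\le\frac3\Lambda\,\#\{b-U>\lambda\}, \tag{6}
$$
$$
\#\{U-b>3\lambda\}\le4\Lambda\,\#\{b-a>\lambda\}+\frac7\Lambda\,\#\{U-a>\lambda\}. \tag{7}
$$

The error of $U$ appears on both sides, but on the right it carries a factor of order $1/\Lambda$. It can be absorbed once $\Lambda$ is large compared with the doubling constant.

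### 5.2 Approximation Guarantees

**Theorem 3 (Ultrametrics).** *Let $\phi$ satisfy (4), and run Algorithms 1 and 2 with $\Lambda=\lceil20\Delta^2\rceil$. For every $D$ and every ultrametric $U^*$, the output satisfies*
$$
\mathcal L(U)\le2^{21}\Delta^{10}\,\mathcal L(U^*).
$$
*In particular, with $\phi(x)=x^p$ and $1\le p<\infty$,*
$$
\|D-U\|_p\le2^{10+21/p}\,\|D-U^*\|_p.
$$

For $\phi(x)=x^p$, the path length $K$ grows exponentially in $p$. This does no harm, since only $K^{1/p}$ enters the norm. Once $K\ge n-1$, all paths are checked, as in the exact spanning tree solution for $p=\infty$.

We pass to tree metrics by the pivot transformation of Agarwala et al. (1999); see also Cohen-Addad et al. (2024) and Kipouridis (2023). We include a proof that covers general losses.

**Theorem 4 (Tree metrics).** *Let $\phi$ satisfy (4). With $n$ calls to the algorithm of Theorem 3, one obtains a tree metric $T$ such that, for every tree metric $T^*$,*
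$$
\mathcal L(T)\le2^{23}\Delta^{13}\,\mathcal L(T^*).
$$
*In particular, with $\phi(x)=x^p$ and $1\le p<\infty$, we have $\|D-T\|_p\le2^{13+23/p}\|D-T^*\|_p$.*

## 6 Discussion

We have shown that enforcing path optimality on short paths, and then voting among spanning tree backbones, fits a tree within a constant factor in every $\ell_p$ norm. Three questions remain. First, our constants and running time are large, and we have not tried to optimize them or to test the method on data. A small constant for least squares would be of practical value. Second, the proof counts all pairs equally, so it does not cover arbitrary weights on the pairs. Lastly, the algorithm is tuned to a loss that is a sum over pairs. We do not know whether a constant factor is possible for every symmetric norm of the errors.

## Supplementary Materials

### Proof of Lemma 1

Suppose first that $Z\not\subseteq B_t(x,R)$. Since $Z$ is connected in $G_t$, it contains nodes at distances $0,7,14,\ldots,7\Lambda^2$ from $x$. The balls of radius 3 around these nodes are disjoint, and each has at least $\Lambda^j$ nodes. All of them lie in both $B_t(Z,3)$ and $B_t(x,R+3)$. So $Z$ is not compact, and $|B_t(x,R+3)|\ge\Lambda^{j+2}$.

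If instead $Z\subseteq B_t(x,R)$, then $B_t(Z,3)\subseteq B_t(x,R+3)$. This gives the required bound when $Z$ is not compact. ∎

### Proof of Theorem 1

In any iteration, the violation gives $r_{e_0}+r_{e_i}<\theta_i$ for all $i\ge1$. Hence $r_{e_i}<\theta_i$ for all $i\ge0$. Each iteration therefore strictly increases some $r_e$ within the set $\{|D_e-D_f|:f\text{ a pair}\}$, so there are $O(n^4)$ iterations. The choice of $\delta$ preserves $\phi(r_e)\le c_e$ for all $e$.

Put $r^*=2|D-U^*|$, and consider one iteration. Since $U^*$ is an ultrametric, some $i\ge1$ has $U^*_{e_0}\le U^*_{e_i}$. For this $i$,
$$
\theta_0\le\theta_i\le|D_{e_0}-U^*_{e_0}|+|D_{e_i}-U^*_{e_i}|\le\max(r^*_{e_0},r^*_{e_i}).
$$
So some $l\in\{0,i\}$ has $\theta_l\le r^*_{e_l}$. If $\delta>0$, then before the update,
$$
c_{e_l}+\delta\le\phi(\theta_l)\le\phi(r^*_{e_l}).
$$
Thus the iteration raises $\sum_e\min\{c_e,\phi(r_e^*)\}$ by at least $\delta$, while it raises $\sum_ec_e$ by at most $(K+1)\delta$. At termination,
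$$
\sum_e\phi(r_e)\le\sum_ec_e\le(K+1)\sum_e\phi(r^*_e)\le\Delta(K+1)\mathcal L(U^*).
$$
Since $b-a=2r$, one more use of (4) completes the proof. ∎

### Proof of Lemma 2

Suppose a group $A$ is merged into a larger group $A^+$ through a proposal $Z$. Both the core of $A$ and $A\cap Z$ contain more than half of $A$. Hence the core of $A$ meets $A\cap Z$, which lies in the core of $A^+$.

Let $X=P\cap\mathrm{Far}$ in case (a), and $X=P\cap\mathrm{Near}$ in case (b). For $v\in X$, list its successive groups $\{v\}=A_0\subset A_1\subset\cdots\subset A_m=P$. Their cores have $d_t$-diameter at most $R$, and consecutive cores intersect. One of these cores meets $\mathrm{Near}$ and one meets $\mathrm{Far}$. In particular, $d_t(y,\cdot)$ is finite on all of them.

Let $I_i$ be the smallest real interval containing the values of $d_t(y,\cdot)$ on the core of $A_i$. Consecutive intervals intersect, so their union is an interval, and it contains $2R+2$. Each $I_i$ has length at most $R$. Therefore some $I_i$ lies in $[R+2,3R+2]$, which means that the core of $A_i$ lies in $\mathrm{Mid}$.

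We have shown that $X$ is covered by groups $A\subseteq P$ whose cores lie in $\mathrm{Mid}$. Each of them satisfies
$$
|A\cap X|\le|A\setminus\mathrm{Mid}|\le|A|/\Lambda\le\eta\,|A\cap\mathrm{Mid}|.
$$
The maximal such groups are disjoint, and summing over them gives the result. ∎

### Proof of Theorem 2

Since $\Lambda\ge3$, we have $\eta\le1/2$ and $2\eta\le3/\Lambda$.

**1. Count the early pairs.**

Let $A$ and $A'$ be two distinct groups that are merged at time $t$ through a proposal $Z$. All pairs between them have $U=t$, and every pair of nodes arises in this way exactly once. It is enough to prove (6) for the pairs between $A$ and $A'$.

Write $d=d_{t+\lambda}$. We claim that, for each $y\in A'$,
$$
|\{x\in A\setminus Z:d(x,y)>K\}|\le\eta\,|\{x\in A:d(x,y)>1\}|. \tag{8}
$$
If $y$ has no neighbor in $A\cap Z$ at time $t+\lambda$, this follows from $|A\setminus Z|\le\eta|A\cap Z|$. Otherwise, all of $Z$ is within distance $R+1$ of $y$. The core of $A$ meets $Z$, so Lemma 2(a), applied at time $t+\lambda$, gives (8). The same claim holds with $A$ and $A'$ exchanged.

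If $a_{xy}>t+\lambda$, then $d(x,y)>K$ by (3). As $Z$ has diameter at most $R$, at least one of $x,y$ lies outside $Z$. Also, $d(x,y)>1$ means $b_{xy}>t+\lambda$. Summing (8) and its mirror image proves (6), with the constant $2\eta\le3/\Lambda$.

**2. Set up the count of late pairs.**

Call a pair *late* if $U-b>3\lambda$. For a node $y$, define
$$
W(y)=\{v\ne y:U_{vy}-a_{vy}>\lambda\},\qquad F(y)=\{v\neq y:b_{vy}-a_{vy}>\lambda\}.
$$
Put $w=\#\{U-a>\lambda\}$ and $f=\#\{b-a>\lambda\}$, so that $\sum_y|W(y)|=2w$ and $\sum_y|F(y)|=2f$.

For a late pair $xy$, put
$$
t_0=b_{xy},\qquad k=|N_{t_0}(x)\cup N_{t_0}(y)|,
$$
and define $j$ by $\Lambda^j\le k<\Lambda^{j+1}$. For $t\ge t_0$, the set $N_t(x)\cup N_t(y)$ is connected, has diameter at most 3, and has at least $k$ nodes. All its nodes are therefore $j$-heavy. For each $0\le i\le j$, it lies in a single $i$-component, which we denote by $Z^i(t)$.

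Both $Z^i(t)$ and $B_t(Z^i(t),3)$ increase with $t$. So $Z^i(t)$ can lose compactness, but cannot regain it.

**3. Count the late pairs whose surroundings grow.**

Say that a late pair is of *type I* if $Z^j(t_0+2\lambda)$ is not compact. By Lemma 1, the ball $S=B_{t_0+2\lambda}(x,R+3)$ then has at least $\Lambda^{j+2}>\Lambda k$ nodes.

Take $v\in S\setminus\{x,y\}$. Since $R+4\le K$, (3) gives $a_{vx},a_{vy}\le t_0+2\lambda$. On the other hand,
$$
\max(U_{vx},U_{vy})\ge U_{xy}>t_0+3\lambda.
$$
So $v\in W(x)\cup W(y)$. This also holds for $v=x$ and $v=y$, because the pair is late. Hence some endpoint $z\in\{x,y\}$ has $|W(z)|>\Lambda k/2$, and we assign the pair to $z$.

Among the pairs assigned to a node $z$, take one with the largest $b$, and let $t_0$ and $k$ be its values. Every pair assigned to $z$ has its other endpoint in $N_{t_0}(z)$. Their number is thus at most $k<2|W(z)|/\Lambda$. Summing over $z$,
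$$
\#\{\text{type I}\}\le4w/\Lambda. \tag{9}
$$

**4. Classify the other late pairs.**

Let $xy$ be late and not of type I. Then $Z^j(t)$ is compact throughout $[t_0,t_0+2\lambda]$. No $Z^i(t)$ with $i\le j-2$ is a compact $i$-component, since it has at least $k\ge\Lambda^{i+2}$ nodes. So, on this interval, the proposal containing $x$ is $Z^{j-1}(t)$ for as long as that component is compact, and $Z^j(t)$ afterwards. When $j=0$, it is always $Z^0(t)$.

Set $\tau=t_0$ if $j\ge1$ and $Z^{j-1}(t_0+\lambda)$ is compact. Otherwise, set $\tau=t_0+\lambda$. In either case, the proposal $Z(t)$ containing $x$ satisfies
$$
Z(t)\text{ increases with }t,\qquad N_t(x)\cup N_t(y)\subseteq Z(t),\qquad\text{for }t\in[\tau,\tau+\lambda]. \tag{10}
$$

Consider the following conditions on the ordered pair $(x,y)$, where $P=P_\tau(x)$:
$$
\text{(II)}\quad|P\cap N_\tau(y)|\le|P|/\Lambda,\qquad\qquad\text{(III)}\quad|P\cap F(y)|>|P|/(2\Lambda).
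$$
We claim that, if both fail, then $P_{\tau+\lambda}(x)$ votes for $Z(\tau+\lambda)$.

Since (II) fails, the core of $P$ meets $N_\tau(y)$. It therefore lies in $\mathrm{Near}$, defined by $y$ and the time $\tau$. So $|P\cap\mathrm{Mid}|\le|P|/\Lambda$, and Lemma 2(a) gives $|P\cap\mathrm{Far}|\le|P|/(2\Lambda)$. By (3), every $v\in P$ outside $\mathrm{Far}\cup F(y)$ has $b_{vy}\le a_{vy}+\lambda\le\tau+\lambda$. As (III) fails, all but at most $|P|/\Lambda$ nodes of $P$ lie in $N_{\tau+\lambda}(y)$. By (10), the set $P$ votes for $Z(\tau+\lambda)$. This proves the claim if $P$ is still the group of $x$ at time $\tau+\lambda$.

Otherwise, $P$ is merged into a larger group at some time $t\in(\tau,\tau+\lambda]$. More than $|P|/\Lambda$ nodes of $P$ lie in $N_\tau(y)\subseteq Z(t)$, so $P$ cannot vote for any proposal other than $Z(t)$. The new group therefore votes for $Z(t)$. Since $Z(\cdot)$ increases, induction over the later merges shows that the group of $x$ votes for $Z(t')$ at every $t'\in[t,\tau+\lambda]$. This proves the claim.

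The claim applies equally to $(y,x)$, with the same $\tau$ and $Z(\cdot)$. If both conditions failed in both orders, (5) would give $U_{xy}\le\tau+\lambda\le t_0+2\lambda$, contrary to lateness. Hence every late pair that is not of type I satisfies (II) or (III) in at least one order.

**5. Count the ordered pairs satisfying (II).**

Fix $y$. Let $X$ be the set of nodes $x$ such that $xy$ is late, is not of type I, and $(x,y)$ satisfies (II). Write $\tau_x$ for the time chosen in Step 4.

Pick $x\in X$ with the largest $\tau_x$, record the group $P_{\tau_x}(x)$, and remove its nodes from consideration. Repeat until all of $X$ is covered. The recorded groups are disjoint: each later choice lies outside the earlier groups, and its time is no greater than theirs.

Consider a recorded group $P=P_\tau(x)$, with $\tau=\tau_x$. Every $x'\in X\cap P$ has $b_{x'y}\le\tau_{x'}\le\tau$. Every $v\in P$ has $U_{vx}\le\tau<U_{xy}$, so $U_{vy}=U_{xy}>\tau+\lambda$. Together with (3), these facts give
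$$
X\cap P\subseteq N_\tau(y),\qquad P\cap B_\tau(y,K)\subseteq W(y).
$$
We also have
$$
|P\cap N_\tau(y)|\le\eta\,|P\cap B_\tau(y,K)|.
$$
Indeed, if the core of $P$ lies in $B_\tau(y,K)$, the right side is at least $|P|/\Lambda$, and (II) applies. Otherwise the core meets $\mathrm{Far}$, and Lemma 2(b) applies.

Summing over the recorded groups gives $|X|\le\eta|W(y)|$. Summing over $y$,
$$
\#\{\text{ordered pairs satisfying (II)}\}\le2\eta w\le3w/\Lambda. \tag{11}
$$

**6. Count the ordered pairs satisfying (III).**

Fix $y$. If $(x,y)$ satisfies (III), then $x$ lies in a group $P$ with $|P|<2\Lambda|P\cap F(y)|$. The maximal groups with this property are disjoint, so their union has at most $2\Lambda|F(y)|$ nodes. Summing over $y$,
$$
\#\{\text{ordered pairs satisfying (III)}\}\le4\Lambda f. \tag{12}
$$

Adding (9), (11) and (12) proves (7). ∎

### Proof of Theorem 3

Define, entrywise,
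$$
g=b-a,\qquad q=g+\max(0,\;a-U,\;U-b).
$$
Since $a\le D\le b$, each of $|D-U|$, $b-U$ and $U-a$ is at most $q$.

If $q>4\lambda$, then $g>\lambda$, or $a-U>3\lambda$, or $U-b>3\lambda$. By Theorem 2, for every $\lambda>0$,
$$
\#\{q/4>\lambda\}\le5\Lambda\,\#\{g>\lambda\}+\frac{10}{\Lambda}\,\#\{q>\lambda\}.
$$
The arrays $q/4$, $g$ and $q$ take finitely many values. On these values, $\phi$ agrees with a nonnegative combination of functions $1(x>\lambda)$ with $\lambda>0$, because it is nondecreasing and vanishes at zero. Therefore,
$$
\Delta^{-2}\sum_e\phi(q_e)\le\sum_e\phi(q_e/4)\le5\Lambda\sum_e\phi(g_e)+\frac{10}\Lambda\sum_e\phi(q_e).
$$
Our choice of $\Lambda$ gives $10/\Lambda\le\Delta^{-2}/2$, so the last term can be moved to the left. We obtain
$$
\mathcal L(U)\le\sum_e\phi(q_e)\le10\Lambda\Delta^2\sum_e\phi(g_e)\overset{(a)}\le220\,\Lambda^3\Delta^4\,\mathcal L(U^*)\overset{(b)}\le2^{21}\Delta^{10}\,\mathcal L(U^*),
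$$
where $(a)$ uses Theorem 1 and $K+1=21\Lambda^2+3\le22\Lambda^2$, and $(b)$ uses $\Lambda\le21\Delta^2$ and $220\cdot21^3<2^{21}$. For the norm bound, set $\Delta=2^p$ and take $p$th roots. ∎

### Proof of Theorem 4

**1. Construct a tree for each pivot.**

For $o\in V$, put $h_u=D_{ou}$ and $H=2\max_uh_u$. Define
$$
D'_{uv}=H+D_{uv}-h_u-h_v\ge0\qquad(u\ne v).
$$
Let $U$ be the ultrametric that Theorem 3 fits to $D'$. For $u\neq v$, set
$$
\gamma_{uv}=\min\{h_u,\;h_v,\;(H-U_{uv})_+/2\},\qquad T^o_{uv}=h_u+h_v-2\gamma_{uv}.
$$
For distinct $u,v,w$, the ultrametric inequality gives $\gamma_{uv}\ge\min(\gamma_{uw},\gamma_{wv})$. Take a segment $[0,h_u]$ for each node $u$, and glue the segments of $u$ and $v$ along $[0,\gamma_{uv}]$. The inequality for $\gamma$ makes this gluing transitive. The result is a rooted tree in which the tips of the two segments are at distance $T^o_{uv}$. So $T^o$ is a tree metric. We return the $T^o$ of least cost.

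**2. Compare with $T^*$.**

Put $E=|D-T^*|$. By averaging, some pivot $o$ has $\sum_u\phi(E_{ou})\le2\mathcal L(T^*)/n$. Fix this pivot, and let $S_{uv}=E_{uv}+E_{ou}+E_{ov}$. Since $S_{uv}$ is at most four times the largest of its three terms, (4) gives
$$
\sum_e\phi(S_e)\le\Delta^2\Big\{\mathcal L(T^*)+(n-1)\sum_u\phi(E_{ou})\Big\}\le3\Delta^2\mathcal L(T^*). \tag{13}
$$

In the tree $T^*$, the paths from $o$ to $u$ and to $v$ share a segment of length $\gamma^*_{uv}=(T^*_{ou}+T^*_{ov}-T^*_{uv})/2$. These lengths satisfy $\gamma^*_{uv}\ge\min(\gamma^*_{uw},\gamma^*_{wv})$. Hence $U^*_{uv}=(H-2\gamma^*_{uv})_+$, for $u\ne v$, defines an ultrametric. Because $D'\ge0$, it satisfies $|D'-U^*|\le S$. By Theorem 3,
$$
\sum_e\phi(|D'_e-U_e|)\le2^{21}\Delta^{10}\sum_e\phi(S_e). \tag{14}
$$

By its definition, $T^o_{uv}$ is the projection of
$$
h_u+h_v-H+U_{uv}=D_{uv}+(U_{uv}-D'_{uv})
$$
onto the interval $[\,|h_u-h_v|,\;h_u+h_v\,]$. The triangle inequality for $T^*$ shows that $D_{uv}$ is within $S_{uv}$ of this interval. Projection is 1-Lipschitz, so $|D-T^o|\le|D'-U|+S$.

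Finally, (4) implies $\phi(x+y)\le\Delta\{\phi(x)+\phi(y)\}$. Combining this with (13) and (14),
$$
\mathcal L(T^o)\le3\Delta^3(2^{21}\Delta^{10}+1)\,\mathcal L(T^*)\le2^{23}\Delta^{13}\,\mathcal L(T^*).
$$
Setting $\Delta=2^p$ and taking $p$th roots gives the norm bound. ∎
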